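\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Fp}{\mathbb{F}_{p}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Sur}{\mathrm{Sur}}
\DeclareMathOperator{\crs}{cr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}
\title{A mod-$p$ Milnor--Moore theorem for finite complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a simply connected finite complex of dimension at most $n$, where
$n\geq 4$, and let $p\geq 5n/2+6$ be a prime. We show that the algebra
$H_{*}(\Omega X;\Fp)$ is generated by the image of the mod-$p$ Hurewicz
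homomorphism. We deduce that it is the universal enveloping algebra of a Lie
algebra of classes carried by spheres and Moore spaces, and that every primitive
class of degree not divisible by $2p$ is carried in this way. The results hold in
all degrees, with no hypothesis on torsion or finite generation.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies how much of the mod-$p$ homology of a loop space is accounted
for by its homotopy groups. Over the rationals all of it is: by the theorems of
Cartan--Serre and Milnor--Moore~\cite{MM}, if $X$ is simply connected then
$H_{*}(\Omega X;\mathbb{Q})$ is the universal enveloping algebra of
$\pi_{*}(\Omega X)\otimes\mathbb{Q}$. Statements of this kind at a prime underlie
the work of Cohen, Moore and Neisendorfer on torsion in homotopy
groups~\cite{CMN}, and many product decompositions of loop spaces.

Fix an odd prime $p$, and for $m\geq 2$ let $P^{m}=S^{m-1}\cup_{p}e^{m}$ be the
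Moore space. Call a class in $H_{m}(\Omega X;\Fp)$, $m\geq 1$, \emph{mod-$p$
spherical} if it is the image of the top homology class under a pointed map
$S^{m}\to\Omega X$ or $P^{m}\to\Omega X$. These classes form a graded Lie
subalgebra $L_{X}$ of the primitives~\cite{N}. For $m\geq 2$ its degree $m$ part is
the image of the mod-$p$ Hurewicz homomorphism
\[\pi_{m}(\Omega X;\Z/p)=[P^{m},\Omega X]\longrightarrow H_{m}(\Omega X;\Fp).\]

Suppose that $X$ is a simply connected finite complex and $p\geq\dim X$.
Anick~\cite{A2} proved that $H_{*}(\Omega X;\Fp)$ is primitively generated, and
Halperin~\cite{H} proved that it is the enveloping algebra of a graded Lie algebra.
That Lie algebra is extracted from an algebraic model, and these theorems leave
open whether its elements come from homotopy. Anick's local Milnor--Moore
theorem~\cite{A3} compares the model with homotopy groups only in a range of degrees
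bounded in terms of $p$. This does not suffice, since loop space homology need not
be finitely generated~\cite{Le} and may have torsion at every prime~\cite{A1,Av}.
The problem, then, is whether $L_{X}$ generates $H_{*}(\Omega X;\Fp)$ for almost
all $p$. We solve it, with a bound on $p$ that depends only on the dimension.

\begin{theorem}\label{main}
Let $X$ be a simply connected finite $CW$-complex of dimension at most $n$, where
$n\geq 4$, and let $p$ be a prime with $p\geq 5n/2+6$. Then:
\begin{itemize}
\item[(a)] the algebra $H_{*}(\Omega X;\Fp)$ is generated by $L_{X}$;
\item[(b)] there is a graded Lie subalgebra $E\subseteq L_{X}$ for which
$UE\to H_{*}(\Omega X;\Fp)$ is an isomorphism of Hopf algebras;
\item[(c)] the primitives of $H_{*}(\Omega X;\Fp)$ are spanned by $L_{X}$ and the
iterated $p^{\mathrm{th}}$ powers of its elements of even degree. In particular,
every primitive class whose degree is not divisible by $2p$ is mod-$p$ spherical.
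\end{itemize}
\end{theorem}

For wedges of spheres and Moore spaces, part~(a) follows from the Bott--Samelson
theorem. At almost all primes it was known for rationally elliptic
complexes~\cite{MW}, for cofibres of maps between finite wedges of
spheres~\cite{A4}, for complexes built by semi-inert cell attachments~\cite{B}, and
for moment-angle complexes and related spaces~\cite{SV}. For a general finite
complex, Scott~\cite{Sc} treated loop space homology modulo torsion and showed that
the Hurewicz image has finite index in the primitives in each degree. Part~(a) is
also predicted by Anick's conjecture on product decompositions of
$\Omega X$~\cite{A5}: such a decomposition makes $\Sigma\Omega X$ a wedge of spheres
and Moore spaces (see~\cite{SV}), and $\Omega\Sigma\Omega X\to\Omega X$ is onto in
homology. We prove~(a) directly and make no claim about the decomposition itself.
The bound on $p$ has the right order, as~(a) fails for a complex of dimension
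$2p+1$ (Remark~\ref{sharp}).

The method is to filter the chains on $\Omega X$ multiplicatively, so that a class
coming from $\pi_{j}(\Omega X)$ has weight $2j-1$. Call $2i-w$ the \emph{stem} of an
element of degree $i$ and weight $w$. Mod-$p$ homotopy classes of every degree then
lie in stems $1$ and~$3$, and in stems up to $p-3$ the homology of the associated
graded algebra is free commutative on them (Proposition~\ref{band}). This band of
stems is enough to map a deformed, truncated cobar construction to the chains on
$\Omega X$. The homology of the source is generated, in all stems, by homotopy
classes and by classes that map to zero. Because $X$ has no cells above
dimension~$n$, the map has a section up to homotopy.

Sections~\ref{sec:comb} to~\ref{sec:htpy} contain the combinatorial, algebraic and
homotopy theoretic ingredients. Theorem~\ref{main} is proved in
Section~\ref{sec:proof}, and Section~\ref{sec:cons} applies it to homotopy groups
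and cohomology operations.

\section{Combinatorial preparation}\label{sec:comb}

The filtration will come from functors on finite pointed sets. Until the end of
Section~\ref{sec:proof}, $p\geq 17$ is a prime and $k=\Fp$. Chains and homology have
coefficients in $k$. Diagram categories, colimits and tensor products of spaces,
spectra and complexes are meant in the $\infty$-categorical sense. Bigraded objects
have a degree $i$ and a weight $w$, and only the degree contributes to signs. The
stem is $2i-w$, so differentials lower it by~$2$.

Let $\Gamma$ be the category of finite pointed sets, and let $\Sur$ be the category
of finite sets and surjections. For a finite set $I$, let $\A^{I}$ be the functor
$A\mapsto A^{\wedge I}$ on $\Gamma$. Then $\A^{I}\wedge\A^{J}=\A^{I\sqcup J}$, and a
surjection $I\to J$ induces a diagonal map $\A^{J}\to\A^{I}$. Write $k[\A^{I}]$ for
the reduced linearization.

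Let $F$ be a functor from $\Gamma$ to abelian groups, complexes or spectra. Its
\emph{cross-effect} $\crs_{I}F$ is the total fibre of the cube $J\mapsto F(J_{+})$,
$J\subseteq I$, whose maps send deleted elements to the basepoint. The cube is split
and $F(I_{+})=\bigoplus_{J\subseteq I}\crs_{J}F$. Hence cross-effects are exact,
commute with colimits and with homology or homotopy groups, and detect equivalences.
The functor $\crs_{I}$ is represented by $\A^{I}$, so $I\mapsto\crs_{I}F$ is a functor
on $\Sur$. For example, $\crs_{J}k[\A^{I}]$ has basis $\Sur(I,J)$, and likewise for
spectra. By Pirashvili's theorem~\cite{P}, taking cross-effects is an equivalence
from $\Gamma$-modules to $\Sur$-modules.

Say that a $\Gamma$-complex $F$ has \emph{stems $\geq s$} if $H_{i}(\crs_{I}F)=0$
whenever $2i-|I|<s$. For a $\Gamma$-spectrum use $\pi_{i}$ in place of $H_{i}$. The
condition is preserved by extensions and colimits.

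\begin{lemma}\label{tensor}
If $F$ has stems $\geq s$ then it can be built from cells $\Sigma^{i}\A^{I}$ with
$2i-|I|\geq s$. If also $F'$ has stems $\geq s'$, then the objectwise tensor or smash
product of $F$ and $F'$ has stems $\geq s+s'$.
\end{lemma}

\begin{proof}
These cells have stems $\geq s$, because $\Sur(I,J)$ is empty for $|J|>|I|$. By
attaching them repeatedly we obtain a map $\widetilde{F}\to F$ which is an
isomorphism on $H_{i}\crs_{I}$, or on $\pi_{i}\crs_{I}$, whenever $2i-|I|\geq s$. The
other groups vanish on both sides, so the map is an equivalence. The second
statement follows from $\A^{I}\wedge\A^{J}=\A^{I\sqcup J}$.
\end{proof}

For a $\Gamma$-complex $F$ over $k$ and $w\in\Z$, define
\[(\Phi F)_{w}=\hocolim_{I\in\Sur,\ |I|\geq w}\crs_{I}F.\]
This is the filtration of $F(S^{0})$ by polynomial degree familiar from functor
calculus. Indeed, a singleton is terminal among nonempty sets in $\Sur$, so
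$(\Phi F)_{w}\simeq F(S^{0})$ for $w\leq 0$. The maps
$t\colon(\Phi F)_{w}\to(\Phi F)_{w-1}$ make $\Phi F=\bigoplus_{w}(\Phi F)_{w}$ a
bigraded complex of $k[t]$-modules, where $t$ has degree $0$, weight $-1$ and
stem~$1$. Put $\gr F=\Phi F\otimes_{k[t]}k$. Its weight $w$ part $\gr_{w}F$ is the
cofibre of $(\Phi F)_{w+1}\to(\Phi F)_{w}$.

\begin{lemma}\label{phi}
The functors $\Phi$ and $\gr$ preserve colimits and are symmetric monoidal.
Moreover:
\begin{itemize}
\item[(a)] $\Phi k[\A^{I}]$ is free over $k[t]$ on one generator of degree $0$ and
weight $|I|$;
\item[(b)] there is a monoidal equivalence $\Phi F/(t-1)\simeq F(S^{0})$;
\item[(c)] if $F$ has stems $\geq s$, or has homology only in degrees $\geq m$, then
the homology of $\Phi F$ and of $\gr F$ satisfies the same bound.
\end{itemize}
\end{lemma}

\begin{proof}
By Pirashvili's theorem, $\Gamma$-complexes are the same as complexes of
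$\Sur$-modules, with the $k[\A^{I}]$ as the representable objects. As
$I\mapsto k[\A^{I}]$ is symmetric monoidal, the objectwise tensor product corresponds
to Day convolution. Therefore $k$-linear, colimit preserving, symmetric monoidal
functors on $\Gamma$-complexes correspond to symmetric monoidal functors on
$\Sur^{\mathrm{op}}$~\cite[Section~4.8.1]{Lu}.

The homotopy colimit of $\Sur(I,-)$ over sets of size at least $w$ is contractible if
$w\leq|I|$ and empty otherwise. This gives~(a). It also shows that $\Phi$ extends the
symmetric monoidal functor $I\mapsto k[t]e_{I}$, where $I\to J$ induces
$e_{J}\mapsto t^{|I|-|J|}e_{I}$. Setting $t=1$ gives the constant functor $k$, as does
evaluating at $S^{0}$, and~(b) follows. Part~(c) follows from~(a) and
Lemma~\ref{tensor} for stems, and from the definition for degrees.
\end{proof}

For an abelian group $N$ and $u\geq 1$, let $N^{(u)}$ be the $\Gamma$-module with
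$\crs_{I}N^{(u)}=N$ for $1\leq|I|\leq u$, with all surjections between such sets acting
as the identity, and with all other cross-effects zero. In low stems it behaves like
a single cell of weight~$u$.

\begin{lemma}\label{acyclic}
Let $N$ be a $k$-vector space. In stems less than $p-1-u$, the homology of
$\gr N^{(u)}$ consists of one copy of $N$, in degree $0$ and weight $u$. It is the
image of $\crs_{I}N^{(u)}$ for $|I|=u$.
\end{lemma}

\begin{proof}
We may take $N=k$. Then $(\Phi k^{(u)})_{w}$ is the chain complex of the nerve of the
full subcategory of $\Sur$ on nonempty sets with $w\leq|I|\leq u$. So $\gr_{w}k^{(u)}$
is trivial unless $1\leq w\leq u$, and $\gr_{u}k^{(u)}$ computes $H_{*}(\Sigma_{u})$.
Recall that $H_{i}(\Sigma_{m})=0$ for $0<i<2p-3$ and all $m$. Weights $w\leq u-p+1$
contribute only to stems at least $p-1-u$. It therefore suffices to show that
$H_{i}(\gr_{w}k^{(u)})=0$ for $i<2p-3$, whenever $w\geq 1$ and $0<u-w\leq p-2$.

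Filter $k^{(u)}$ by the submodules $k^{(v)}$, $v\leq u$. Let $|I|=v$, and divide
$k[\A^{I}]$ by the submodule whose cross-effects are spanned by the non-bijective
surjections. The homotopy orbits of $\Sigma_{v}$ on this quotient give
$k^{(v)}/k^{(v-1)}$. The category of surjections from $I$ to sets of size at least $w$
is equivalent to the poset of partitions of $I$ with at least $w$ blocks, and the
bijections correspond to the discrete partition $\hat{0}$. Consequently
\[\gr_{w}\bigl(k^{(v)}/k^{(v-1)}\bigr)\simeq\bigoplus_{\lambda}C(\lambda)_{hG_{\lambda}}.\]
Here $\lambda$ runs over orbit representatives of partitions of $I$ with exactly $w$
blocks, $G_{\lambda}$ is the stabilizer, and $C(\lambda)$ is spanned in degree $q$ by
the chains $\hat{0}=\lambda_{0}<\cdots<\lambda_{q}=\lambda$.

Write $G_{\lambda}=\Sigma_{m}\times G'$, where $\Sigma_{m}$ permutes the singleton
blocks and acts trivially on $C(\lambda)$. As $v-w\leq p-2$, there are fewer than $p$
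other blocks and each has fewer than $p$ elements. Thus $G'$ has order prime to $p$,
and the summand for $\lambda$ has homology
$H_{*}(\Sigma_{m})\otimes H_{*}(C(\lambda))_{G'}$.

The interval $[\hat{0},\lambda]$ is a product of partition lattices, so
$H_{*}(C(\lambda))$ is a tensor product over the blocks. A block of size $b$
contributes the homology of the partition lattice, concentrated in degree $b-1$.
Integrally this is free abelian, and its complexification is the sign representation
tensored with the representation induced from a faithful character of the cyclic
subgroup generated by a $b$-cycle~\cite{St}. By Frobenius reciprocity it has no
trivial summand if $b\geq 3$. As $b<p$, its coinvariants mod $p$ then vanish. If there
are two blocks of size $2$, interchanging them acts by $-1$, and again the
coinvariants vanish.

In degrees less than $2p-3$ only two contributions remain: a copy of $k$ in degree
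$0$ from $v=w$, and a copy of $k$ in degree $1$ from $v=w+1$. The categories of sets
with sizes in $[w,u]$ and in $[w+1,u]$ are both nonempty and connected, so
$H_{0}(\gr_{w}k^{(u)})=0$. Hence the two contributions cancel.
\end{proof}

\section{Algebraic preparation}\label{sec:alg}

\subsection{Truncated cobar constructions}
Let $V$ be a bigraded vector space of finite type, concentrated in positive degrees,
with an ordered homogeneous basis. The free graded commutative algebra $\Sym(V)$ has a
basis of \emph{ordered monomials}, that is, nondecreasing words in which no element of
odd degree is repeated.

Let $B=\bigoplus_{i\geq 0}B_{i}$ be the divided power coalgebra on the suspension
$sV$. Its cobar construction $(T,d)$ is the tensor algebra on
$Z_{1}\oplus Z_{2}\oplus\cdots$, where $Z_{i}=s^{-1}B_{i}$ and $Z_{1}=V$. Give $Z_{i}$
\emph{level} $i-1$ and extend additively, so that $d$ lowers level by $1$. We use the
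Koszul property of $\Sym(V)$~\cite{Pr} in two forms. The homology of $T$ is $\Sym(V)$,
concentrated in level $0$, and the twisted tensor product $B\otimes_{\tau}\Sym(V)$ is a
resolution of $k$. Let $T_{c}\subseteq T$ be the subalgebra generated by
$Z_{1},\ldots,Z_{c}$. It is the cobar construction of $B_{\leq c}$, and it agrees with
$T$ in levels at most $c-1$.

The next lemma is a graded form of a classical property of the quotient of a
polynomial ring by a power of its maximal ideal, going back to Golod~\cite{Go}.

\begin{lemma}\label{golod}
For $c\geq 2$ the algebra $H(T_{c},d)$ is generated by $V$ and $d(Z_{c+1})$.
\end{lemma}

\begin{proof}
Let $J$ be the kernel of $T_{c}\to\Sym(V)$. For a left differential $T_{c}$-module $M$
put $K(M)=B_{\leq c}\otimes_{\tau}M$, with differential $\partial$. Then $K(T_{c})$ has
homology $k$. The truncated Koszul complex $K(\Sym(V))$ has homology $k\oplus N$,
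where $N=\partial(B_{c+1}\otimes\Sym(V))$. Hence the connecting map $N\to H(K(J))$ is
an isomorphism.

Let $\gamma\in B_{c+1}$, let $z=s^{-1}\gamma$, and let $m\in T_{1}$ be a word. In
$B\otimes_{\tau}T$ we have $\partial(\gamma\otimes m)=\pm 1\otimes zm+y$, where
$y\in K(T_{c})$ lifts the corresponding element of $N$. So
$\partial y=\pm 1\otimes d(z)m$. It follows that $H(K(J))$ has a basis of classes
$1\otimes d(z_{\alpha})m_{\alpha}$.

The map to $J$ from the free left $T_{c}$-module on the cycles
$d(z_{\alpha})m_{\alpha}$ therefore becomes a quasi-isomorphism after applying $K$. It
is itself a quasi-isomorphism, since the lowest nonzero homology group of its cone
would survive the application of $K$. Thus each class in $H(T_{c})$ is a polynomial in
$V$ plus a sum $\sum y_{\alpha}d(z_{\alpha})m_{\alpha}$, with the $y_{\alpha}$ classes
of smaller degree. Induction on the degree finishes the proof.
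\end{proof}

\subsection{Filtered models in a band of stems}
We now deform $d$, following the construction of filtered models by Halperin and
Stasheff~\cite{HS}, and keep track of the stems that are used. A \emph{standard
monomial} is a product $t^{e}m$ with $m$ an ordered monomial.

\begin{proposition}\label{model}
Let $c\geq 2$ and suppose that $V$ lies in stems $1$ and $3$. Let $R$ be a bigraded
differential $k[t]$-algebra on which $t$ is injective, with $H(R)$ in stems $\geq 0$.
Suppose given a bigraded linear map $V\to H(R)$ such that the elements of $V$ graded
commute in $H(R/t)$, and the ordered monomials give a basis of $H(R/t)$ in stems at
most $5c+3$. Then:
\begin{itemize}
\item[(a)] the standard monomials give a basis of $H(R)$ in stems at most $5c+1$;
\item[(b)] there is a $k[t]$-algebra differential $D$ on $T_{c+1}[t]$, with $D(V)=0$
and $D(Z_{i+1})\subseteq T_{i}[t]$, and a map of differential algebras
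$\varphi\colon T_{c+1}[t]\to R$ inducing the given map on $V$;
\item[(c)] for this $D$, the $k[t]$-algebra $H(T_{c}[t],D)$ is generated by $V$ and
$D(Z_{c+1})$, and the subalgebra generated by $V$ is spanned by standard monomials.
\end{itemize}
\end{proposition}

\begin{proof}
The connecting map $H(R/t)\to H(R)$ lowers the stem by $3$, and it vanishes in stems
at most $5c+3$ because the ordered monomials lift. So $t$ is injective on $H(R)$ in
stems at most $5c$. With superscripts denoting stems, for $s\leq 5c+1$ there is an
exact sequence
\[0\longrightarrow H(R)^{s-1}\stackrel{t}{\longrightarrow}H(R)^{s}
   \longrightarrow H(R/t)^{s}\longrightarrow 0.\]
Part~(a) follows by induction on $s$.

If $x$ is a word of level $\ell$, say that $t^{e}x$ has \emph{type} $(\ell,-e)$. Order
types lexicographically. The type of a general element is the largest type of its
terms, and its \emph{leading part} is the sum of the terms of that type. The stems of
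$Z_{i}$ lie between $3i-2$ and $5i-2$. In particular they are positive, so only
finitely many types occur in a given stem, and we may argue by induction on type.

We construct $D$ and $\varphi$ on $T_{i}[t]$ by induction on $i$, subject to the
condition
\begin{equation}\label{lower}
Dz-dz\ \text{ has type less than }(r-2,0)\quad\text{for }z\in Z_{r},\ 2\leq r\leq i.
\end{equation}
This implies that if $x$ has type $\theta$ and leading part $x_{0}$, then $Dx-dx_{0}$
has type less than $\theta-(1,0)$. In particular the leading part of a $D$-cycle is a
$d$-cycle. For $i\geq 2$ we claim:

\smallskip
$(\ast)$ \emph{If $y\in T_{i}[t]$ is a $D$-cycle of type $\theta\leq(i-2,0)$, then
$y=Dy'+m$, where $y'$ has type at most $\theta+(1,0)$ and $m$ is a linear combination
of standard monomials.}
\smallskip

Indeed, in levels at most $i-2$ the homology of $(T_{i},d)$ is $\Sym(V)$. So the
leading part of $y$ equals $dy_{0}'+m_{0}$, where all terms of $y_{0}'$ have type
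$\theta+(1,0)$ and $m_{0}$ is a combination of standard monomials of type $\theta$.
Then $y-Dy_{0}'-m_{0}$ is a cycle of smaller type, and $(\ast)$ follows by induction.

To start the construction, put $D(V)=0$ and let $\varphi$ send $V$ to representing
cycles. Suppose $D$ and $\varphi$ are defined on $T_{i}[t]$ with $i\leq c$, and let $z$
be a basis element of $Z_{i+1}$. The stem of $dz$ is at most $5(i+1)-4\leq 5c+1$, so
part~(a) applies in this stem and below. We need a $D$-cycle $x\in T_{i}[t]$ in the
bidegree of $dz$ such that $x-dz$ has type less than $(i-1,0)$ and $\varphi(x)$ is a
boundary. We then set $Dz=x$ and let $\varphi(z)$ be a chain bounding $\varphi(x)$.

If $i=1$, then $dz$ is a combination of graded commutators in $V$, so $\varphi(dz)$
vanishes in $H(R/t)$. By~(a) it is homologous to $t\varphi(m)$ for a combination $m$ of
standard monomials. Take $x=dz-tm$.

If $i\geq 2$, then $D(dz)$ is a cycle of type less than $(i-2,0)$, since $d^{2}=0$. By
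$(\ast)$ it equals $Dy'+m$, with $y'$ of type less than $(i-1,0)$. Now $\varphi(m)$ is a
boundary, so $m=0$ by~(a). Hence $dz-y'$ is a cycle. By~(a) again, its image is
homologous to $\varphi(m')$ for a combination $m'$ of standard monomials. These have
level $0<i-1$, so we may take $x=dz-y'-m'$. This proves~(b).

Finally, let $y\in T_{c}[t]$ be any $D$-cycle. By Lemma~\ref{golod} its leading part is
$dy_{0}'+f(V,dZ_{c+1})$ for a noncommutative polynomial $f$ over $k[t]$, and we may
assume that all terms have the type of $y$. By~\eqref{lower},
$y-Dy_{0}'-f(V,DZ_{c+1})$ is a cycle of smaller type. Induction gives the first
statement in~(c). The second is $(\ast)$ for cycles of level $0$.
\end{proof}

Observe that part~(c) holds in every stem, although the hypotheses concern only a
bounded range of stems.

\section{Homotopy theoretic preparation}\label{sec:htpy}

We use two natural towers from Goodwillie calculus~\cite{G}. In each, the map to the
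$r^{\mathrm{th}}$ stage is at least $r$-connected and the $0^{\mathrm{th}}$ stage is
trivial.
\begin{itemize}
\item[(G1)] A simply connected space $W$ maps to a tower with $r^{\mathrm{th}}$ layer
$\Omega^{\infty}\bigl((\partial_{r}\wedge W^{\wedge r})_{h\Sigma_{r}}\bigr)$, where the
underlying spectrum of $\partial_{r}$ is a wedge of spheres of dimension
$1-r$~\cite{J,AM}.
\item[(G2)] If $M$ is a spectrum with $\pi_{i}M=0$ for $i\leq 0$, then
$\Sigma^{\infty}\Omega^{\infty}M$ maps to a tower with $r^{\mathrm{th}}$ layer
$(M^{\wedge r})_{h\Sigma_{r}}$. The map to the first stage is the counit~\cite{AK}.
\end{itemize}

\subsection{Connected covers as cross-effects}
A \emph{$\Gamma$-space} is a functor $Y$ from $\Gamma$ to pointed spaces with $Y(\ast)$
contractible. No Segal condition is imposed. For $I$ nonempty put
$\crs_{I}Y=\Map_{*}(\A^{I},Y)$. Since $\A^{I}$ is the total cofibre of the cube of
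representable functors $A\mapsto A^{\times J}$, $J\subseteq I$, it is compact, and
$\crs_{I}Y$ is the total fibre of the split cube $J\mapsto Y(J_{+})$. If $Y$ has simply
connected values, it follows that $\crs_{I}Y$ is simply connected and
$\pi_{m}\crs_{I}Y=\crs_{I}\pi_{m}Y$. Evaluation at $S^{0}$ gives a map
$\crs_{I}Y\to Y(S^{0})$, which is the map induced by the surjection from $I$ to a
singleton.

\begin{proposition}\label{gamma}
Let $X$ be simply connected. There is a $\Gamma$-space $Y$ with simply connected values
such that $Y(S^{0})\simeq X$ and $\pi_{j+1}Y\cong(\pi_{j+1}X)^{(2j-1)}$ for all
$j\geq 1$.
\end{proposition}

\begin{proof}
Call $(m,I)$ admissible if $I$ is nonempty and $2m-|I|\geq 3$. We build $Y$ together
with a map $Y(S^{0})\to X$. Begin with a wedge of copies of $S^{m}\wedge\A^{I}$, one for
each admissible pair and each element of $\pi_{m}X$. For each admissible pair and each
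element of the kernel of $\pi_{m}\crs_{I}Y\to\pi_{m}X$, attach a cell
$D^{m+1}\wedge\A^{I}$ and extend the map to $X$ over $D^{m+1}$. Repeat this countably
many times. The resulting $Y$ has simply connected values, and by compactness
$\pi_{m}\crs_{I}Y\to\pi_{m}X$ is an isomorphism for every admissible pair. Taking
$|I|=1$ gives $Y(S^{0})\simeq X$. The isomorphisms are compatible with all surjections.

It remains to show that $\crs_{I}\pi_{m}Y=0$ if $2m-|I|<3$. By construction
$\Sigma^{\infty}Y$ has stems $\geq 3$. By Lemma~\ref{tensor}, the $\Gamma$-spectrum
$(\partial_{r}\wedge Y^{\wedge r})_{h\Sigma_{r}}$ has stems at least
$3r+2(1-r)=r+2\geq 3$. Apply (G1) objectwise. Exactness of $\crs_{I}$ gives the required
vanishing at each stage of the tower, and hence for $Y$.
\end{proof}

\subsection{Eilenberg--Mac Lane objects}
For a $\Gamma$-space $W$ put
\[h(W)=H(\gr C_{*}(W)).\]
By Lemma~\ref{phi}, $h$ takes products to tensor products. So $h(W)$ is a bigraded
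coalgebra, and it is a connected Hopf algebra if $W$ is a loop object with connected
values.

Let $P$ be $S^{m}$ or $P^{m}$. A map $P\to\crs_{I}W$ is the same as a map
$P\wedge\A^{I}\to W$. By Lemma~\ref{phi}(a), the top class of $P$ then determines a
class in $H(\Phi C_{*}(W))$ of degree $m$ and weight $|I|$. Setting $t=1$ turns it into
the image of the top class under $P\to W(S^{0})$. Its image in $h(W)$ is primitive,
because the reduced part of $h(P\wedge\A^{I})$ lies in the single weight $|I|>0$.

Let $\pi$ be a finitely generated abelian group, and let $\pi[p]$ be the subgroup
killed by $p$. Fix $j\geq 1$ and a set $I$ with $2j-1$ elements. Let
$K=K(\pi^{(2j-1)},j)$, so that $\crs_{I}K=K(\pi,j)$. Choose maps $S^{j}\to K(\pi,j)$
representing a basis of $\pi/p$, and maps $P^{j+1}\to K(\pi,j)$ whose restrictions to
$S^{j}$ form a basis of $\pi[p]$. Let $V_{j}$ be the vector space with one basis element
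for each of these maps, of weight $2j-1$ and of degree $j$ or $j+1$ respectively. Then
$V_{j}$ lies in stems $1$ and $3$, and it maps to the primitives of $h(K)$.

\begin{lemma}\label{em}
The complex $C_{*}(K)$ has stems $\geq 0$, and the ordered monomials in $V_{j}$ give a
basis of $h(K)$ in stems less than $p$.
\end{lemma}

\begin{proof}
Write $K=\Omega^{\infty}M$, where $M=\Sigma^{j}H\pi^{(2j-1)}$, and let $Q=Hk\wedge M$.
The mod-$p$ homology of the spectrum $H\pi$ is $\pi/p$ in degree $0$, $\pi[p]$ in degree
$1$, and zero in degrees $2$ to $2p-3$. We have $H_{j+i}(Q)=H_{i}(H\pi)^{(2j-1)}$, so
$Q$ has stems $\geq 1$. Apply Lemma~\ref{acyclic} to the Postnikov filtration of $Q$.
As $2j+p-1-(2j-1)=p$, it shows that in stems less than $p$ the homology of $\gr Q$ is
$\pi/p\oplus\pi[p]$, in weight $2j-1$ and degrees $j$ and $j+1$. By the choice of maps,
the composite $V_{j}\to h(K)\to H(\gr Q)$ is an isomorphism in these stems.

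By (G2), $\widetilde{C}_{*}(K)$ is approximated in any given range of degrees by a
finite tower with layers $(Q^{\otimes r})_{h\Sigma_{r}}$. The $r^{\mathrm{th}}$ layer
has stems $\geq r$, which proves the first statement. Apply $\gr$ to the tower. In stems
less than $p$, the layers with $r\geq p$ contribute nothing, and a layer with $r<p$
contributes $\Sym^{r}(V_{j})$. So in each bidegree of stem less than $p$, the dimension
of $h(K)$ is at most that of $\Sym(V_{j})$.

On the other hand, $V_{j}$ injects into the primitives of $h(K)$. Ordered monomials of
length less than $p$ in independent primitives are independent. To see this, take a
relation whose longest monomials have length $r$ and apply the reduced coproduct with
$r$ factors. This kills the shorter monomials and symmetrizes the longest ones, and
$r!$ is a unit. A monomial of stem less than $p$ has length less than $p$, so the lemma
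follows by counting dimensions.
\end{proof}

\section{The filtered loop space and the proof of Theorem~\ref{main}}\label{sec:proof}

Let $X$ be a simply connected space of finite type. Take $Y$ as in
Proposition~\ref{gamma} and put $G=\Omega Y$. Let $G_{j}$ be the objectwise
$(j-1)$-connected cover of $G$. There are fibrations of loop objects
\[G_{j+1}\longrightarrow G_{j}\longrightarrow
   K_{j}=K\bigl((\pi_{j}\Omega X)^{(2j-1)},j\bigr).\]
If $|I|=2j-1$, then $\crs_{I}G_{j}$ is the $(j-1)$-connected cover of $\Omega X$. We may
therefore choose the maps defining $V_{j}$, for $\pi=\pi_{j}\Omega X$, as maps into
$\crs_{I}G_{j}$. Put $V=\bigoplus_{j\geq 1}V_{j}$, with basis ordered by increasing $j$.
We obtain a map $V\to H(\Phi C_{*}(G))$, and on setting $t=1$ each basis element becomes
a mod-$p$ spherical class in $H_{*}(\Omega X)$.

\begin{proposition}\label{band}
The complex $C_{*}(G)$ has stems $\geq 0$. The elements of $V$ graded commute in $h(G)$,
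and the ordered monomials in $V$ give a basis of $h(G)$ in stems at most $p-3$.
\end{proposition}

\begin{proof}
The Serre spectral sequence $H_{*}(K_{j})\otimes H_{*}(G_{j+1})\Rightarrow H_{*}(G_{j})$
is a spectral sequence of $\Gamma$-modules. In a given range of degrees $G_{j}$ is
acyclic for large $j$. So downward induction, using Lemmas~\ref{tensor} and~\ref{em},
shows that every $C_{*}(G_{j})$ has stems $\geq 0$.

Let $\Lambda=\gr C_{*}(G_{j+1})$ and $N=\gr C_{*}(G_{j})$. Since $K_{j}$ is the homotopy
quotient of $G_{j}$ by $G_{j+1}$, Lemma~\ref{phi} gives
$N\otimes_{\Lambda}k\simeq\gr C_{*}(K_{j})$. Let $U_{j}$ be spanned by the ordered
monomials in $V_{j}$ of stem less than $p$. They define a map of right
$\Lambda$-modules $U_{j}\otimes\Lambda\to N$, with cone $N'$, say. By Lemma~\ref{em},
$H(N'\otimes_{\Lambda}k)$ lies in stems $\geq p$. With respect to degree, $\Lambda$ is
connected and $N'$ is bounded below. So $N'$ has a semifree model with basis
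$H(N'\otimes_{\Lambda}k)$. As $H(\Lambda)$ lies in stems $\geq 0$, we conclude that
$H(N')$ lies in stems $\geq p$. The connecting map lowers the stem by $2$, so
\[U_{j}\otimes h(G_{j+1})\longrightarrow h(G_{j})\]
is an isomorphism in stems at most $p-3$. The reduced part of $h(G_{j})$ vanishes below
degree $j$. Iterating from $G_{1}=G$ therefore gives the asserted basis.

The elements of $V$ are primitive, so in these stems $h(G)$ is isomorphic to $\Sym(V)$
as a coalgebra. The monomials involved have length less than $p$, so the only
primitives are those in $V$, which have odd stem. A graded commutator of two basis
elements of $V$ is primitive of stem $2$, $4$ or $6$. It is therefore zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $c=\lfloor n/2\rfloor$. Then $c\geq 2$, $\dim X\leq 2c+1$ and $5c+3\leq p-3$. In
particular $p\geq 17$.

(a) By Lemma~\ref{phi}, $\Phi C_{*}(G)$ is an associative algebra in the derived category
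of bigraded $k[t]$-modules. Represent it by a cofibrant differential $k[t]$-algebra
$R$~\cite[Section~4.1.8]{Lu}. Then $t$ is injective on $R$, $H(R)$ lies in stems
$\geq 0$, and $H(R/t)=h(G)$. Proposition~\ref{band} supplies the remaining hypotheses of
Proposition~\ref{model}, and we obtain $\varphi\colon T_{c+1}[t]\to R$.

Let $R_{0}$ be the weight zero subalgebra of $R$. Multiplication by $t$ is an isomorphism
on $H(R)$ in weights $\leq 0$, so $R_{0}\to R/(t-1)$ is a quasi-isomorphism. By
Lemma~\ref{phi}(b), $R_{0}$ is thus quasi-isomorphic to $C_{*}(\Omega X)$ as a
differential algebra. Let $F$ be the weight zero subalgebra of $T_{c}[t]$, and let
\[\varphi_{0}\colon F\longrightarrow R_{0}\]
be the restriction of $\varphi$. All the $Z_{i}$ have positive weight. So by
Proposition~\ref{model}(c), $H(F)$ is generated by classes $t^{w}x$, where $x$ has weight
$w$ and lies in $V$ or in $D(Z_{c+1})$. The classes of the first kind map into $L_{X}$.
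Those of the second kind map to zero, because $\varphi$ is defined on $Z_{c+1}$. It
remains to show that $\varphi_{0}$ is onto in homology.

The elements of $D(Z_{c+1})$ have degree at least $2c$. So in degrees less than $2c$,
$H(F)$ is spanned by the standard monomials of weight zero. In weight zero the stem is
twice the degree, and $4c\leq 5c+1$. By Proposition~\ref{model}(a), the same monomials
give a basis of $H(R_{0})$ in degrees at most $2c$. Hence $H(\varphi_{0})$ is an
isomorphism below degree $2c$ and is onto in degree $2c$.

Factor $\varphi_{0}$ as a quasi-isomorphism $F\to F'$ followed by a surjection
$F'\to R_{0}$. The kernel of the surjection has no homology below degree $2c$. The
Adams--Hilton model~\cite{AH} gives a quasi-isomorphism $\mathbf{A}\to R_{0}$, where
$\mathbf{A}$ is a tensor algebra on generators of degrees between $1$ and
$\dim X-1\leq 2c$. This map lifts to $F'$ one generator at a time, since the obstruction
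for a generator of degree $m$ lies in $H_{m-1}$ of the kernel. Therefore
$H(\varphi_{0})$ is onto in every degree, and~(a) is proved.

(c) Write $H=H_{*}(\Omega X)$ and let $\mathcal{P}$ be its space of primitives. By~(a),
$H$ is primitively generated, so it is the restricted enveloping algebra of
$\mathcal{P}$~\cite{MM}. By the restricted Poincar\'{e}--Birkhoff--Witt theorem, no
proper restricted Lie subalgebra of $\mathcal{P}$ generates $H$. Thus $\mathcal{P}$ is
generated by $L_{X}$ as a restricted Lie algebra. Since $L_{X}$ is closed under brackets,
this says that $\mathcal{P}$ is spanned by $L_{X}$ and its iterated $p^{\mathrm{th}}$
powers.

(b) As $p$ is odd and $p\geq\dim X$, Halperin's theorem~\cite{H} gives an isomorphism of
Hopf algebras $H\cong UE_{0}$ for some graded Lie algebra $E_{0}$. Then $\mathcal{P}$ is
also spanned by $E_{0}$ and its iterated $p^{\mathrm{th}}$ powers. The identity
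$\mathrm{ad}(x^{p})=\mathrm{ad}(x)^{p}$ gives
\[[E_{0},E_{0}]=[\mathcal{P},\mathcal{P}]=[L_{X},L_{X}].\]
By~(a) there is a graded subspace $W\subseteq L_{X}$ mapping isomorphically onto the
indecomposables $E_{0}/[E_{0},E_{0}]$ of $H$. Put $E=W\oplus[L_{X},L_{X}]$. This is a Lie
subalgebra of $L_{X}$ that generates $H$, and it has the same dimension as $E_{0}$ in each
degree. So $UE\to H$ is onto, and by the Poincar\'{e}--Birkhoff--Witt theorem it is an
isomorphism.
\end{proof}

\begin{remark}
One cannot always take $E=L_{X}$. In $H_{*}(\Omega S^{3})=\Fp[x]$ the class $x^{p}$ is
mod-$p$ spherical, being carried by the bottom Moore space $P^{2p}$ of the $2$-connected
cover of $\Omega S^{3}$. So $UL_{S^{3}}\to H_{*}(\Omega S^{3})$ is not injective.
\end{remark}

\section{Consequences for homotopy groups and cohomology operations}\label{sec:cons}

In this section $X$ and $p$ are as in Theorem~\ref{main}. First, the loop space homology
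of $X$ is a quotient of that of a wedge of spheres and Moore spaces.

\begin{corollary}
There is a finite type wedge $W$ of $2$-spheres and mod-$p$ Moore spaces, and a map
$f\colon W\to X$, such that $\Omega f$ is onto in mod-$p$ homology. Consequently, two
pointed maps $X\to X'$ that agree on $\pi_{2}$ and on all mod-$p$ homotopy groups induce
the same map $H_{*}(\Omega X;\Fp)\to H_{*}(\Omega X';\Fp)$.
\end{corollary}

\begin{proof}
Represent a basis of $L_{X}$ by maps from $S^{1}$ or $P^{m}$ to $\Omega X$, and let $f$ be
the wedge sum of their adjoints. The image of $(\Omega f)_{*}$ is a subalgebra containing
$L_{X}$, so it is everything. Two maps as in the statement become homotopic after
composition with $f$.
\end{proof}

Next, loop space homology gives lower bounds for the homotopy groups of $X$ in each
individual degree. Define integers $\varepsilon_{m}$ by
\[\sum_{i\geq 0}\dim H_{i}(\Omega X;\Fp)\,z^{i}=
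  \prod_{m\ \mathrm{odd}}(1+z^{m})^{\varepsilon_{m}}
  \prod_{m\ \mathrm{even}}(1-z^{m})^{-\varepsilon_{m}},\]
and let $b_{m}$ be the rank of the Bockstein $\beta$ on the primitives of
$H_{m}(\Omega X;\Fp)$.

\begin{corollary}
For every $m\geq 2$ the group $\pi_{m+1}(X;\Z/p)$ has order at least
$p^{\varepsilon_{m}}$. If $2p$ does not divide $m$, then $(\Z/p)^{b_{m}}$ is a direct
summand of $\pi_{m}(X)$.
\end{corollary}

\begin{proof}
By Theorem~\ref{main}(b), $\varepsilon_{m}=\dim E_{m}$, and $E_{m}$ lies in the image of
$\pi_{m}(\Omega X;\Z/p)=\pi_{m+1}(X;\Z/p)$. For the second statement, choose primitives
$x_{1},\ldots,x_{b_{m}}$ of degree $m$ with independent Bocksteins. By
Theorem~\ref{main}(c) they are carried by maps $P^{m}\to\Omega X$. Restricting to the
bottom cells gives a homomorphism $(\Z/p)^{b_{m}}\to\pi_{m-1}(\Omega X)$. Its composite with
the Hurewicz map to $H_{m-1}(\Omega X;\Fp)$ sends the basis to the classes $\pm\beta x_{i}$.
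This composite is an injection of vector spaces, so the homomorphism is split injective.
\end{proof}

Finally, the theorem has a stable consequence. It strengthens Anick's result that
$p^{\mathrm{th}}$ powers vanish in $\widetilde{H}^{*}(\Omega X;\Fp)$~\cite{A2}; compare
also~\cite{MW}.

\begin{corollary}\label{steenrod}
The reduced powers $\mathcal{P}^{i}$, $i>0$, act trivially on $H^{*}(\Omega X;\Fp)$.
\end{corollary}

\begin{proof}
By the Cartan formula, the dual of the total reduced power is an algebra endomorphism of
$H_{*}(\Omega X;\Fp)$. It fixes every mod-$p$ spherical class, so by
Theorem~\ref{main}(a) it is the identity.
\end{proof}

\begin{remark}\label{sharp}
The complex $X=\Sigma\mathbb{C}P^{p}$ has dimension $2p+1$. The map
$\mathbb{C}P^{p}\to\Omega X$ is onto in cohomology, so $\mathcal{P}^{1}$ acts nontrivially
on $H^{*}(\Omega X;\Fp)$. By the proof of Corollary~\ref{steenrod}, $L_{X}$ does not
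generate. Thus Theorem~\ref{main}(a) cannot hold for all complexes of dimension at most
$n$ unless $p\geq n/2$. We do not know the best constant between $1/2$ and $5/2$.
\end{remark}

\end{document}
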